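# Large-type Artin groups are virtually poly-free

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu and Ye proved that triangle Artin groups are virtually poly-free, except possibly for the labels $(2,3,m)$ with $m\ge7$ odd. They also showed that these exceptional groups do not split as graphs of free groups. We give a method that needs no such splitting. It shows that every Artin group of large type, of any rank, is virtually normally poly-free. It also settles all the exceptional triangle groups other than $(2,3,7)$.

## 1. Introduction

Let $A$ be an Artin group with finite standard generating set $S$ and labels $m_{st}\in\{2,3,\dots,\infty\}$. Let $W$ be its Coxeter group and $P=\ker(A\to W)$ the pure Artin group. The group $A$ has *large type* if all labels are at least $3$.

A group is *poly-free* if it has a finite subnormal series with free quotients, of any rank. It is *normally poly-free* if the terms can be chosen normal in the whole group. Bestvina [Be] asked whether Artin groups are virtually poly-free.

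**Previous results.**

- Right-angled Artin groups (Duchamp–Krob, Howie, Hermiller–Šunić [HS]), even Artin groups of FC type [BMP], and even Artin groups of large type [BG] are poly-free.
- The spherical types $A_n,B_n,D_n,F_4,I_2(m)$ [Br] and the four classical affine families [Ro, LR] are virtually poly-free.
- Jankiewicz and Schreve [JS] proved virtual normal poly-freeness for the two-dimensional Artin groups satisfying Jankiewicz's criterion [Ja] for a virtually algebraically clean splitting as a graph of free groups.
- Wu and Ye [WY, Theorem 1.6] proved virtual poly-freeness for triangle Artin groups other than $\mathrm{Art}_{2,3,m}$ with $m\ge7$ odd. They proved that those groups do not split as graphs of free groups [WY, Theorem 1.3], and left their virtual poly-freeness open.

**New results.**

**Theorem A.** *If $A$ has large type, then $P$ is normally poly-free, and $A$ has a normally poly-free subgroup of finite index.*

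**Theorem B.** *Let $A=\mathrm{Art}_{2,3,m}$ with $9\le m<\infty$. Then $P$ is poly-free and $A$ is virtually poly-free. For $m\ge10$, $A$ is virtually normally poly-free.*

Together with [WY], Theorem B leaves only one triangle group, $\mathrm{Art}_{2,3,7}$. We do not settle that case. The passage to finite index is necessary in both theorems, by [WY, Theorem 1.7].

We also extend the non-splitting phenomenon of Wu and Ye to large type. Thus Theorem A covers infinitely many groups with no splitting of the kind used in [JS, WY].

**Proposition C.** *If $|S|\ge7$ and all labels are finite and odd, then $A$ does not split as a graph of free groups.*

Poly-free groups are locally indicable and have finite asymptotic dimension [DS]. Normally poly-free groups satisfy the $K$- and $L$-theoretic Farrell–Jones conjecture [BKW]. Hence Theorem A gives the following.

**Corollary D.** *Every large-type Artin group has finite asymptotic dimension. It has a finite-index subgroup that is locally indicable, hence left-orderable, and satisfies the Farrell–Jones conjecture.*

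For large type, the first assertion strengthens the exactness theorem of Blufstein, Chepoi, Gui and Osajda [BCGO].

**Method.** We order the walls of $W$ by height. This builds $P$ by adding one stable letter for each wall (§3). We then construct finitely many free-by-free quotients of $P$ (§4), and show that every edge group of this tower embeds in one of them (§5). Their common kernel is then free.

Several ingredients have precedents. The presentation of $P$ is of the kind found by Salvetti [Sa]. Adding roots by height is familiar from ideal arrangements [ABCHT]. Quotients that are injective on edge groups were used by Wu [Wu], and amalgams along free factors in [JS, WY].

## 2. Walls and a presentation of $P$

In §§2–6 we assume that no three elements of $S$ generate a finite subgroup of $W$. The following facts are standard [BB, Da].

The group $W$ acts on $\mathbb R^S$, with basis the simple roots $\alpha_s$. It preserves the form given by $(\alpha_s,\alpha_s)=2$ and $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$.

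The Davis complex $\Sigma$ is a simply connected $2$-complex with vertex set $W$ and edges $\{w,ws\}$. For each coset $w\langle s,t\rangle$ with $m_{st}<\infty$ it has a $2m_{st}$-gon, called a *polygon* of *type* $\{s,t\}$ and *label* $m_{st}$.

A *wall* $H$ is the fixed set of a reflection $r_H$. It is a tree that separates $\Sigma$ into two components. Its roots are $\pm\alpha_H$, with $\alpha_H$ positive. Each edge $e$ is bisected by exactly one wall $H$, and we write $e\in H$.

Two distinct walls meet in at most one point, the centre of a polygon. If they meet, we say they *cross*. This happens if and only if $|(\alpha_H,\alpha_{H'})|<2$. In that case the inner product is $2\cos(j\pi/m)$, where $m$ is the label of the polygon and $0<j<m$.

Each polygon has a *bottom* vertex, of least length, and an opposite *top* vertex. The *level* of a vertex in the polygon is its distance from the bottom. A generator $s$ is a *descent* of $w$ if $\ell(ws)<\ell(w)$, or equivalently if $w\alpha_s$ is negative. An element has at most two descents. If it has two descents $s,t$, it is the top of a polygon of type $\{s,t\}$.

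In a polygon of label $m$, one path from bottom to top crosses walls $H_1,\dots,H_m$ in order, and the other crosses them in reverse order. We call $H_2,\dots,H_{m-1}$ the *inner* walls of the polygon. The positive roots $\beta_k=\alpha_{H_k}$ lie in a Euclidean plane at successive angles $\pi/m$. With $\beta_0=-\beta_m$ and $\beta_{m+1}=-\beta_1$,
$$\beta_{k-1}+\beta_{k+1}=2\cos(\pi/m)\,\beta_k\qquad(1\le k\le m).\tag{1}$$

Introduce a generator $\mu_e$ for each edge $e$. In a given polygon, let $x_k$ and $y_k$ be the generators of the two edges bisected by $H_k$, on the first and second path respectively. Put
$$L_k=x_{k-1}\cdots x_1,\qquad R_k=x_m\cdots x_{k+1}.$$

**Lemma 2.1.** *Choose any index $p\in\{1,\dots,m\}$ for each polygon, and put $c=L_pR_p$. Then $P$ is presented by the generators $\mu_e$ and the following relations for each polygon:*
$$y_k=L_k^{-1}x_kL_k\quad(k\le p),\qquad y_k=R_kx_kR_k^{-1}\quad(k>p),\tag{T}$$
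$$x_p^{-1}x_ix_p=c\,x_i\,c^{-1}\quad(i\ne p).\tag{C}$$

*Proof.* Consider the cover of the presentation complex of $A$ with fundamental group $P$. It has vertex set $W$ and two oppositely directed edges for each edge of $\Sigma$. For each vertex of each polygon, it has a $2$-cell equating the two directed paths of length $m$ to the opposite vertex.

The upward edges, with the $2$-cells based at bottom vertices, form a copy of $\Sigma$. Collapse this simply connected subcomplex, and let $\mu_e$ be the downward edge over $e$. The remaining cells give the relations
$$x_k\cdots x_1=y_1\cdots y_k,\qquad y_k\cdots y_m=x_m\cdots x_k\qquad(1\le k\le m).$$

The first family says $y_k=L_k^{-1}x_kL_k$, and the second says $y_k=R_kx_kR_k^{-1}$. These expressions agree if and only if $x_kL_kR_k=L_kR_kx_k$. So they agree for all $k$ if and only if all cyclic permutations of $x_m\cdots x_1$ are equal. Equivalently, one of these permutations, say $x_pc$, commutes with every $x_i$.

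It suffices to require this for $i\ne p$, since $x_pc$ then commutes with $c$ and hence with $x_p$. That requirement is (C). Given (C), either expression for $y_k$ may be used. ∎

For a set $\mathcal B$ of walls, let $P(\mathcal B)$ be the quotient of $P$ obtained by killing $\mu_e$ whenever the wall of $e$ is not in $\mathcal B$. For each $H\in\mathcal B$ there is a homomorphism $\chi_H\colon P(\mathcal B)\to\mathbb Z$ sending $\mu_e$ to $1$ if $e\in H$, and to $0$ otherwise.

If $e=\{w,ws\}$, the $P$-conjugates of $\mu_e$ are the elements $as^2a^{-1}$, with $a\in A$ mapping to $w$. Consequently:

$(*)$ *If $W'\le W$ preserves $\mathcal B$, then $\ker(P\to P(\mathcal B))$ is normal in the preimage of $W'$ in $A$.*

## 3. The tower of HNN extensions

Fix a linear functional $f$ that is positive on the simple roots and injective on the countable set of roots. Order the walls by their *height* $f(\alpha_H)$. We say that the highest wall through a polygon *claims* that polygon.

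**Lemma 3.1.**

1. *Only finitely many walls lie below any given height.*
2. *If $H_p$ claims a polygon, the heights of $H_1,\dots,H_m$ increase up to index $p$ and then decrease.*
3. *If $m\ge3$, the claiming wall is inner.*

*Proof.* (1) Write a positive root as $s_1\cdots s_n\alpha_s$ with $n$ minimal. Each reflection in turn adds a positive multiple of a simple root [BB, Lemma 4.6.2]. That multiple is the absolute value of an inner product of two roots. It is therefore at least $2$ or lies in a fixed finite set. So the height is at least $\varepsilon n$ for a fixed $\varepsilon>0$.

(2) By equation (1), the positive sequence $f(\beta_1),\dots,f(\beta_m)$ is strictly concave.

(3) By equation (1), $\beta_2=2\cos(\pi/m)\beta_1+\beta_m$ is higher than $\beta_1$. Similarly $\beta_{m-1}$ is higher than $\beta_m$. ∎

Let $N(H)$ be the set of walls other than $H$ that pass through a polygon claimed by $H$. This set is finite, and each of its members passes through exactly one such polygon.

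Apply Lemma 2.1 with $p$ always the index of the claiming wall. By Lemma 3.1(2), the conjugating words in the relations (T) for a wall involve only lower walls.

Let $G_n$ be the group whose generators are those of the $n$ lowest walls. Its relations are (T) for these walls, and (C) for the polygons they claim. Then $G_0=1$ and $P=\varinjlim G_n$.

Let $H$ be the $n$th wall. Choose an edge $e_0\in H$, lying on a polygon claimed by $H$ if there is one, and put $\tau=\mu_{e_0}$. Since $H$ is a tree, its relations (T) simply eliminate its other generators. Each becomes $g\tau g^{-1}$, where $g$ is a word in generators of lower walls, taken from the polygons on the path to $e_0$.

For a polygon $v$ claimed by $H$, write $x_p=g_v\tau g_v^{-1}$. Let $E_H$ be the free group on $N(H)$. Define
$$\iota_H\colon E_H\to G_{n-1}$$
by sending the wall $H_i$ of $v$ to $g_v^{-1}x_ig_v$. The relations (C) then give
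$$G_n=\langle G_{n-1},\tau\mid \tau^{-1}\iota_H(\xi)\tau=\iota_H(\varphi(\xi)),\ \xi\in E_H\rangle.\tag{2}$$
Here $\varphi$ is the automorphism of $E_H$ that conjugates the free factor belonging to each $v$ by the word $c$ of that polygon.

Say that a homomorphism $P\to Q$ *detects* $H$ if the composite $E_H\to G_{n-1}\to P\to Q$ is injective.

**Proposition 3.2.** *If $K\trianglelefteq P$ and $P\to P/K$ detects every wall, then $K$ is free.*

*Proof.* Every $\iota_H$ is injective, so (2) is an HNN extension. Hence $P$ is the increasing union of the $G_n$.

The group $K_n=K\cap G_n$ acts on the Bass–Serre tree of (2). The edge stabilisers are trivial, and the vertex stabilisers are conjugates of $K_{n-1}$. So $K_n$ is the free product of $K_{n-1}$, some of its conjugates, and a free group.

By induction, $K_n$ is free, and any basis of $K_{n-1}$ extends to a basis of $K_n$. The union of such bases is a basis of $K$. ∎

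We shall verify detection using the following observation.

**Lemma 3.3.** *If $r$ elements of a free group generate a subgroup that surjects onto $\mathbb Z^r$, then they are a free basis of that subgroup.*

*Proof.* The subgroup is free of rank exactly $r$, and finitely generated free groups are Hopfian. ∎

Note that the maps $\chi_{H'}$, for $H'\in N(H)$, together send the basis of $E_H$ to the standard basis of $\mathbb Z^{N(H)}$.

## 4. Fibred pairs

**Definition.** A *fibred pair* $(\mathcal L,\mathcal F)$ consists of two disjoint sets of walls such that:

- no two walls of $\mathcal F$ cross;
- every polygon met by two walls of $\mathcal L$ is met by a wall of $\mathcal F$.

We use the following fact twice. Suppose that, in a tree of free groups, every edge group is a free factor of both adjacent vertex groups. Then the fundamental group is free, and every vertex group is a free factor of it. To see this, root the tree at any vertex. At each other vertex, choose a free complement to the edge group pointing to the root. The fundamental group is the free product of the root group and these complements.

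**Proposition 4.1.** *Let $(\mathcal L,\mathcal F)$ be a fibred pair and $\mathcal B=\mathcal L\cup\mathcal F$. Then $P(\mathcal F)$ and $\ker(P(\mathcal B)\to P(\mathcal F))$ are free. Moreover, $P\to P(\mathcal B)$ detects every wall $H$ with $N(H)\subseteq\mathcal L$.*

*Proof.* We use Lemma 2.1 with a new choice of indices. If a polygon meets a wall of $\mathcal F$, let $p$ be the index of that wall. Any other polygon meets at most one wall of $\mathcal B$, and contributes at most one relation to $P(\mathcal B)$, of the form $x_k=y_k$.

*Step 1: the walls of $\mathcal L$.* Let $G$ be the group presented by the generators and relations (T) of the walls in $\mathcal L$. By the choice of $p$, these relations involve no generator from $\mathcal F$.

The walls of $\mathcal F$ cut $\Sigma$ into regions, and the dual graph is a tree. For a region $U$, let $G_U$ be generated by the $\mathcal L$-edges in $U$, subject to the relations $x_k=y_k$ from polygons inside $U$. This is a free group in which edges of distinct walls give distinct basis elements.

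Let $v$ be a polygon on $H=H_p\in\mathcal F$. Let $J_v$ be the group presented by the $\mathcal L$-generators of $v$ and their relations (T). It is free on each of the sets
$$\{x_i:i<p\}\cup\{y_i:i>p\},\qquad \{y_i:i<p\}\cup\{x_i:i>p\},$$
where only indices with $H_i\in\mathcal L$ are used. These are the $\mathcal L$-edges of $v$ on the two sides of $H$.

Let $D_H$ be the free product of the $J_v$ over all polygons $v$ on $H$. A wall crosses $H$ at most once. So $D_H$ maps isomorphically onto a free factor of $G_U$, for both regions $U$ adjacent to $H$.

The group $G$ is the fundamental group of the resulting tree of groups. Therefore $G$ is free, and each $D_H$ is a free factor of $G$.

*Step 2: the walls of $\mathcal F$.* Root each tree $H\in\mathcal F$ at an edge, with generator $\tau_H$. In a polygon $v$ on $H$, relation (T) says that $x_p$ and $y_p$ are conjugate by an element of $J_v$. Relation (C) says that either of them acts on $J_v$ by a specified automorphism.

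Use (T) to eliminate all generators of $H$ except $\tau_H$. The generator of $v$ nearer the root becomes $h_v\tau_Hh_v^{-1}$. Here $h_v$ is a product of elements of the groups $J_{v'}$, for polygons $v'$ strictly between $v$ and the root.

By induction on distance from the root, $D_H$ is also the free product of the groups $h_v^{-1}J_vh_v$. The relations (C) prescribe an automorphism of each of these factors. Thus $P(\mathcal B)$ is a multiple HNN extension of $G$, in which each $\tau_H$ conjugates the free factor $D_H$ to itself.

*Step 3: conclusion.* Killing $G$ gives $P(\mathcal F)$, which is therefore free on the $\tau_H$. The kernel acts on the Bass–Serre tree of the HNN extension, with quotient the Cayley tree of $P(\mathcal F)$. So the kernel is a tree of copies of $G$ amalgamated along free factors, and is free.

If $N(H)\subseteq\mathcal L$, the image of $E_H$ lies in this kernel. Lemma 3.3 shows that $H$ is detected. ∎

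Call a fibred pair a *model* if every wall of $\mathcal L$ crosses a wall of $\mathcal F$, and the inner products between roots of walls in $\mathcal L\cup\mathcal F$ take only finitely many values.

**Proposition 4.2.** *For every model $(\mathcal L,\mathcal F)$ there is a fibred pair $(\widehat{\mathcal L},\widehat{\mathcal F})$ with $\mathcal L\subseteq\widehat{\mathcal L}$ that is invariant under a finite-index normal subgroup of $W$.*

*Proof.* All roots have coordinates in the ring $\mathcal O$ generated by the algebraic integers $2\cos(\pi/m_{st})$. Let $I\subset\mathcal O$ be the finite set consisting of the inner products occurring in the model and the inner products of roots of crossing walls.

Every nonzero element of $\mathcal O$ divides a nonzero integer. So there is a prime $q$ such that distinct elements of $I$ are distinct in $\mathcal O/q\mathcal O$, and each nonzero $4-a^2$ with $a\in I$ is invertible there. Below, $\equiv$ denotes congruence modulo $q\mathcal O^S$.

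We need one more finite quotient. For each finite label $m_{st}$ and each divisor $d$ with $1<d<m_{st}$, consider the quotient Coxeter group in which that one label is replaced by $d$. Coxeter groups are residually finite. So this group has a finite quotient into which all its finite standard dihedral subgroups inject. Let $\rho$ be the homomorphism from $W$ to the product of these finitely many finite groups.

Define $\widehat{\mathcal F}$ to be the set of walls $H$ such that $\alpha_H\equiv\pm\alpha_M$ for some $M\in\mathcal F$. Define $\widehat{\mathcal L}$ to be the set of walls $H\notin\widehat{\mathcal F}$ such that, for some $M\in\mathcal L$,
$$\alpha_H\equiv\pm\alpha_M\quad\text{and}\quad\rho(r_H)=\rho(r_M).$$
Both sets are invariant under the subgroup of $\ker\rho$ acting trivially on $(\mathcal O/q\mathcal O)^S$. That subgroup is normal and of finite index in $W$.

Suppose two walls of $\widehat{\mathcal F}$ cross. Their inner product is congruent, hence equal, to an inner product of roots of walls in $\mathcal F$. The former has absolute value less than $2$ and the latter at least $2$, a contradiction. Since each wall of $\mathcal L$ crosses a wall of $\mathcal F$, it follows that $\mathcal L\cap\widehat{\mathcal F}=\emptyset$. Hence $\mathcal L\subseteq\widehat{\mathcal L}$.

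Now let $H,H'\in\widehat{\mathcal L}$ cross in a polygon $v$. Take corresponding walls $M,M'\in\mathcal L$, with roots $\kappa\equiv\alpha_H$ and $\kappa'\equiv\alpha_{H'}$. By the choice of $q$,
$$a:=(\kappa,\kappa')=(\alpha_H,\alpha_{H'}).$$
So $M$ and $M'$ cross in a polygon $v_0$, say of type $\{s,t\}$ and label $m$. Write $a=2\cos(j\pi/m)$ with $0<j<m$, and put $d=\gcd(j,m)$.

We show that $m$ divides the label of $v$. If $d=1$, this holds because the rotation $r_Hr_{H'}$ has order $m$. If $d>1$, then $r_Mr_{M'}$ is conjugate to $(st)^{\pm j}$, so it dies in the factor of $\rho$ indexed by $\{s,t\}$ and $d$. Hence $r_Hr_{H'}$ dies there too. That factor is injective on the dihedral subgroups of all other types, so $v$ has type $\{s,t\}$.

It follows that the linear isometry $\kappa\mapsto\alpha_H$, $\kappa'\mapsto\alpha_{H'}$ takes the $2m$ roots of $v_0$ to roots of $v$. Let $\lambda$ be a root of the wall of $\mathcal F$ through $v_0$, and let $\lambda'$ be its image. By Cramer's rule there are $b,b'\in\mathcal O$ with
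$$(4-a^2)\lambda=b\kappa+b'\kappa'\equiv b\alpha_H+b'\alpha_{H'}=(4-a^2)\lambda'.$$
Thus $\lambda'\equiv\lambda$, and $v$ meets a wall of $\widehat{\mathcal F}$. ∎

**Theorem 4.3.** *Suppose there are finitely many models $(\mathcal L,\mathcal F)$ such that every nonempty $N(H)$ lies in a $W$-translate of one of the sets $\mathcal L$. Then $P$ is normally poly-free and $A$ is virtually normally poly-free.*

*Proof.* Apply Proposition 4.2 and take all translates. This gives finitely many fibred pairs $(\mathcal L_i,\mathcal F_i)$, $1\le i\le n$, such that each $N(H)$ lies in some $\mathcal L_i$. They are all invariant under one finite-index subgroup $W'$.

Put $N_0=P$, and define
$$N_{2i-1}=N_{2i-2}\cap\ker(P\to P(\mathcal F_i)),\qquad N_{2i}=N_{2i-1}\cap\ker(P\to P(\mathcal L_i\cup\mathcal F_i)).$$
By Proposition 4.1, every $N_{j-1}/N_j$ embeds in a free group, and $P\to P/N_{2n}$ detects every wall. By Proposition 3.2, $N_{2n}$ is free. By $(*)$, every $N_j$ is normal in the preimage of $W'$, and in particular in $P$.

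By Haglund–Wise [HW], a finite-index subgroup $W''\le W'$ embeds in a finitely generated right-angled Artin group. Such groups are normally poly-free [HS, Wu], hence so is $W''$. Pull a normal series for $W''$ back to its preimage in $A$, and continue it with the $N_j$. ∎

## 5. Proof of Theorem A

### Planes

A *plane* is the subcomplex $R\subseteq\Sigma$ spanned by a coset $w\langle s,t,u\rangle$ whose three labels are finite. It is dual to a tiling of the Euclidean or hyperbolic plane by triangles.

We identify the polygons of $R$ with the vertices of the tiling, and the walls meeting $R$ with its lines. By the inner product criterion, two such walls cross in $\Sigma$ exactly when the lines cross.

**Lemma 5.1.** *Let $R$ be hyperbolic and let $H$ be one of its lines. There is a point $o_H\in H$ such that every vertex of $R$ of label $m$ claimed by $H$ is at distance less than*
$$d_m:=\operatorname{artanh}\big(\sin(\pi/2m)\big)$$
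*from $o_H$.*

*Proof.* Choose $w$ shortest in its coset. Then $f$ is positive on $w\alpha_s,w\alpha_t,w\alpha_u$. In the hyperboloid model, this gives a point $o$ inside the corresponding tile such that the height of each line $M$ is a fixed multiple of $\sinh d(o,M)$. Let $o_H$ be the foot of the perpendicular from $o$ to $H$.

If a line $M$ through a vertex $v$ makes angle $\theta\le\pi/2$ with the segment $vo$, then $\sinh d(o,M)=\sinh d(o,v)\sin\theta$. So the claiming line $H$ maximises $\theta$, and has $\theta\ge\pi/2-\pi/2m$. Hence
$$\tanh d(v,o_H)=\tanh d(o,v)\cos\theta<\sin(\pi/2m).\qquad∎$$

For the rest of this section, $A$ has large type.

### The polygons claimed by a wall lie in one plane

**Lemma 5.2.** *A vertex of level at least $2$ in a polygon of type $\{s,t\}$ has no descent outside $\{s,t\}$.*

*Proof.* Let $u\notin\{s,t\}$ and put $\delta=\alpha_s+\alpha_t+\alpha_u$. Large type gives $(\delta,\alpha_r)\le0$ for all $r\in S$. The identity $wr\delta=w\delta-(\delta,\alpha_r)w\alpha_r$ shows, by induction on length, that every $w\delta$ has nonnegative coordinates.

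Write the vertex as $wz$, where $w$ is the bottom of the polygon and $z=z_1\cdots z_k$ is a reduced word in $s,t$ with $k\ge2$. Then
$$z\alpha_u=\alpha_u+\sum_{i=1}^k2\cos(\pi/m_{z_iu})\,z_1\cdots z_{i-1}\alpha_{z_i}=\alpha_u+a\alpha_s+b\alpha_t,$$
with $a,b\ge1$. So $wz\alpha_u=w\delta+(a-1)w\alpha_s+(b-1)w\alpha_t$ is positive. ∎

**Lemma 5.3.** *If a wall $H$ is inner in more than one polygon, then all polygons in which it is inner lie in one plane.*

*Proof.* Let $v_1,\dots,v_k$ be successive polygons along a geodesic in the tree $H$, with $H$ inner in $v_1$ and $v_k$. Let $w_i$ be the lower endpoint of the edge common to $v_i$ and $v_{i+1}$. Let $a_i$ be its level in $v_i$, and $b_i$ its level in $v_{i+1}$.

Then $a_1\ge1$ and $b_{k-1}\ge1$. If $m_i$ is the label of $v_i$, then
$$b_{i-1}+a_i=m_i-1\ge2\qquad(1<i<k).$$
By Lemma 5.2, $a_i\ge2$ forces $b_i=0$, and $b_i\ge2$ forces $a_i=0$.

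So $b_i=0$ forces $b_{i+1}=0$, and eventually $b_{k-1}=0$, which is false. Symmetrically, no $a_i$ is zero. Hence all $a_i$ and $b_i$ equal $1$. The intermediate polygons are therefore hexagons in which $H$ is inner.

If $H$ is inner in a polygon containing an edge $e\in H$, that polygon supplies a descent of the lower endpoint of $e$. So at most two such polygons contain $e$. Thus the polygons in which $H$ is inner form a single path.

Each $w_i$ has two descents, so the label joining these two generators is finite. Hence $v_i$ and $v_{i+1}$ lie in a plane. It remains to show that consecutive planes coincide.

Let $v_i$ be an intermediate hexagon, with type $\{s,t\}$ and bottom $w$. Then $\{w_{i-1},w_i\}=\{ws,wt\}$. Let $u$ be the second descent of $ws$, and $u'$ the second descent of $wt$. The two planes have types $\{s,t,u\}$ and $\{s,t,u'\}$.

The vertex $ws$ is the top of a polygon of type $\{s,u\}$ and label at least $3$. So $u$ is a descent of $w$, and $s$ is a descent of $wu$. Likewise $u'$ is a descent of $w$.

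If $u\ne u'$, then $w$ is the top of a polygon of type $\{u,u'\}$. In it, $wu$ has level at least $2$ and has the descent $s$. This contradicts Lemma 5.2. So $u=u'$, and the two planes coincide. ∎

### The models

By Lemmas 3.1(3) and 5.3, every wall $H$ with $N(H)\ne\emptyset$ falls under one of three cases.

**Case 1: $H$ claims one polygon.** Then $(N(H),\{H\})$ is a model.

**Case 2: the claimed polygons lie in a plane with labels $(3,3,3)$.** Let $\mathcal F$ consist of the lines parallel to $H$, including $H$. Let $\mathcal L$ consist of the other lines. Every vertex lies on a line of $\mathcal F$, and all inner products are $\pm1$ or $\pm2$. So this is a model, and $N(H)\subseteq\mathcal L$.

**Case 3: $H$ claims several vertices of a hyperbolic plane.** A tile has angles $\theta_1,\theta_2,\theta_3\le\pi/3$, one of which is at most $\pi/4$. The side opposite $\theta_3$ has length $l$ with
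$$\cosh l=\frac{\cos\theta_3+\cos\theta_1\cos\theta_2}{\sin\theta_1\sin\theta_2}>1.27,$$
so every side is longer than $0.7$. By Lemma 5.1, two claimed vertices are at distance less than $2d_3=\log3<1.1$. Thus $H$ claims exactly two vertices $v,v'$, and they are adjacent.

Any triangle bounded by three lines of the tiling contains exactly one tile at each corner. To see this, regard every tile as a Euclidean equilateral triangle. Interior vertices and non-corner boundary vertices have nonpositive curvature. By Gauss–Bonnet, the three corners contribute at least $2\pi$, so each has angle $\pi/3$.

Let $z_1,z_2$ be the third vertices of the two tiles with side $vv'$. By the previous paragraph, two lines of $N(H)$ can cross only at $v$, $v'$, $z_1$ or $z_2$.

Choose a line $M_i$ through $z_i$ other than $z_iv$ and $z_iv'$. It does not meet $H$, since otherwise we would obtain a triangle with two or more tiles at the corner $z_i$. The lines $M_1,M_2$ lie on opposite sides of $H$, so they are disjoint. Hence $(N(H),\{H,M_1,M_2\})$ is a model.

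There are finitely many $W$-orbits of polygons, of planes, and of pairs of adjacent polygons. So finitely many models suffice up to translation. Theorem 4.3 now proves Theorem A. ∎

## 6. Proof of Theorem B

Now $\Sigma$ is a single hyperbolic plane with labels $2,3,m$, where $m\ge9$. Call the vertices of label $m$ *heavy*. Along any line, the labels between consecutive heavy vertices read either $2$ or $3,2,3$.

Let $l_{i,j}$ be the length of the side joining vertices of labels $i$ and $j$. Then
$$\cosh l_{2,m}=\frac1{2\sin(\pi/m)},\qquad \cosh l_{3,m}=\frac{\cot(\pi/m)}{\sqrt3},\qquad \cosh l_{2,3}=\frac{2\cos(\pi/m)}{\sqrt3}.$$
These lengths increase with $m$, while $d_m$ decreases. For $m\ge9$ we have
$$l_{2,m}>0.92,\quad l_{3,m}>1.03,\quad l_{2,3}>0.40,\qquad d_2<0.882,\quad d_3<0.55,\quad d_m<0.176.$$
For $m\ge10$ we also have $l_{2,m}>1.06$ and $d_m<0.158$.

We apply Lemma 5.1. Suppose first that $H$ claims no heavy vertex. Since $d_2<l_{2,m}$ and $d_3<l_{3,m}$, no heavy vertex lies on the segment from a claimed vertex to $o_H$. So all claimed vertices lie between two consecutive heavy vertices.

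Suppose instead that $H$ claims a heavy vertex $v$ and some other vertex. Their distance is less than $d_2+d_m<1.06$, so they are adjacent. Since $d_3+d_m<l_{3,m}$, the other vertex has label $2$. Since $d_2+d_m<l_{2,m}$ for $m\ge10$, we must have $m=9$. In that case only one neighbour of $v$ on $H$ has label $2$.

So the vertices claimed by $H$ are as in one of the following cases.

- (a) There is at most one.
- (b) They lie among three consecutive vertices with labels $3,2,3$.
- (c) $m=9$, and they are a heavy vertex and an adjacent vertex of label $2$.

### Cases (a) and (b)

In case (a), use the model $(N(H),\{H\})$.

In case (b), let $\mathcal L$ be the five lines other than $H$ through the three vertices. The perpendicular to $H$ at the middle vertex passes through two heavy vertices $z_1,z_2$, at distance $l_{2,m}$ on either side of $H$. The other four lines join the two vertices of label $3$ to $z_1$ and $z_2$.

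Take two lines of $\mathcal L$ that share none of these five vertices. They are exchanged by the half-turn about the middle vertex, which lies on neither, so they are disjoint.

Some line $M_i$ through $z_i$ makes an angle $\theta\in[4\pi/9,\pi/2]$ with the perpendicular. Since $\sin\theta\cosh l_{2,m}>1$, it misses $H$. Hence $(\mathcal L,\{H,M_1,M_2\})$ is a model.

For $m\ge10$, Theorem 4.3 completes the proof.

For $m=9$, Propositions 4.1 and 4.2 give finitely many maps to poly-free groups that detect all walls in cases (a) and (b). It suffices to do the same for case (c). Indeed, the common kernel of all these maps is then free by Proposition 3.2, so $P$ is poly-free. Since $W$ is virtually poly-free, as in the proof of Theorem 4.3, so is $A$.

### Case (c): detecting one wall

Let $v$ be the heavy vertex, and let $C$ be the perpendicular to $H$ at the claimed vertex of label $2$. Put $v'=r_Cv\in H$. Let $\mathcal B_0$ consist of $C$ and all lines through $v$ or $v'$.

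Let $Q(\mathcal B_0)$ be the fundamental group of the complement in $\mathbb C^3$ of the corresponding complexified planes.

By van der Lek [vdL], $P$ is the fundamental group of the complement of all complexified reflection planes in the tube over the open Tits cone. Under this identification the $\mu_e$ are meridians. Inclusion therefore gives homomorphisms
$$P\to P(\mathcal B_0)\to Q(\mathcal B_0),$$
under which the maps $\chi_M$, for $M\in\mathcal B_0$, become winding numbers.

The members of $\mathcal B_0$ that do not pass through $v'$ are exactly the nine members of $N(H)$. The intersection of any two of their planes lies in a plane of $\mathcal B_0$ through $v'$. For two planes through $v$, that plane is $H$. For $C$ and a plane $M$ through $v$, it is $r_CM$.

So projection along the direction of $v'$ is a fibre bundle, as in [FR]. Its fibre is $\mathbb C$ minus nine points. Its base is $\mathbb C^2$ minus nine lines through the origin, which is aspherical with fundamental group $F_8\times\mathbb Z$. We obtain an exact sequence
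$$1\to F_9\to Q(\mathcal B_0)\to F_8\times\mathbb Z\to1.$$

Thus $Q(\mathcal B_0)$ is poly-free of length at most $3$. The image of $E_H$ lies in $F_9$, so Lemma 3.3 shows that $H$ is detected.

### Case (c): detecting all walls with finitely many maps

Choose a closed disc $D$ whose interior contains all crossing points of $\mathcal B_0$. Removing $D$ from the lines of $\mathcal B_0$ leaves finitely many disjoint rays.

**Lemma 6.1.** *There is a finite-index subgroup $W_1\le W$ such that the discs $gD$ and the lines of $g\mathcal B_0$, for $g\in W_1$, form an embedded forest. That is, the discs are disjoint, the rest consists of disjoint segments, each joining a ray of one translate to a ray of another, and there are no cycles of discs and segments.*

*Proof.* Each line is the axis of an element of $W$, so distinct lines have no common ideal point. For each ray $\sigma$, choose a half-plane $U_\sigma$ that contains its end and is bounded by a perpendicular to $\sigma$. Choose these half-planes pairwise disjoint, and each disjoint from $D$ and from the other rays.

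Let $D'\supseteq D$ be a disc containing the feet of these perpendiculars. By residual finiteness, there is a finite-index surface subgroup $W_0\le W$ whose translates of $D'$ are pairwise disjoint.

For $g\in W_0$, follow the ray $g\sigma$ to the first disc $g'D$, with $g'\in W_0$, such that its line belongs to $g'\mathcal B_0$. Such a disc exists because the line is an axis. We arrive along some ray $g'\sigma'$. Join the two discs by the segment just traversed.

Since $gD'$ and $g'D'$ are disjoint, the complement of $g'U_{\sigma'}$ lies in $gU_\sigma$. By induction, everything reached from $gD$ by a non-backtracking path starting along $g\sigma$ lies in $g(\sigma\cup U_\sigma)$. For different $\sigma$ these sets are disjoint, and they miss $gD$. So the discs and segments reachable from $D$ form an embedded tree $X$.

The elements $g\in W_0$ for which $gD$ is a disc of $X$ form a subgroup $W_X$. It acts cocompactly on $X$ and is finitely generated.

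By Scott's theorem [Sc], a compact subset of a cover of a surface, with the cover having finitely generated fundamental group, embeds in some intermediate finite cover. Apply this to $X/W_X$. We get a finite-index subgroup $W_1$ with $W_X\le W_1\le W_0$, such that $gX\cap X=\emptyset$ for all $g\in W_1\setminus W_X$. ∎

Put $\mathcal B=W_1\mathcal B_0$. By Lemma 2.1, $P(\mathcal B)$ has one generator for each segment between consecutive crossing points of $\mathcal B$, and relations only at those points. So it is the free product of the groups $P(g\mathcal B_0)$, for $g\in W_1$, with one identification of two meridians for each segment of the forest.

Replace each $P(g\mathcal B_0)$ by $Q(g\mathcal B_0)$. We obtain a homomorphism $P\to Q$, where $Q$ is a tree of the groups $Q(g\mathcal B_0)$. Each edge group is trivial or generated by a meridian.

The total winding number $Q\to\mathbb Z$ is injective on edge groups. Its kernel is therefore a free product of poly-free groups of length at most $3$.

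Any free product of poly-free groups of length at most $k$ is poly-free. Indeed, map it onto the free product of their top quotients. By Kurosh's theorem, the kernel is a free product of a free group and poly-free groups of length at most $k-1$, so induction applies. Hence $Q$ is poly-free.

Suppose a wall $H'$ in case (c) has configuration $g\mathcal B_0$ with $g\in W_1$. The words defining $\iota_{H'}$ involve only edges of its two claimed polygons. So $E_{H'}$ maps into the vertex group $Q(g\mathcal B_0)$, where we have seen that it embeds. Thus $P\to Q$ detects $H'$.

All configurations in case (c) are $W$-translates of $\mathcal B_0$. Repeating the construction for the finitely many translates of $\mathcal B$ therefore detects all of these walls. This proves Theorem B. ∎

For $m=7$ the inequality $d_3+d_m<l_{3,m}$ is false, and the argument does not apply.

## 7. Proof of Proposition C

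Suppose $A$ acts on a tree without inversions and with free vertex stabilisers. Standard parabolic subgroups of $A$ are the corresponding Artin groups [vdL].

We first examine two generators $a,b$ with label $2k+1$, following [WY, §4]. Put $x=ab$ and $\Delta=x^ka=bx^k$. Then $z=x^{2k+1}=\Delta^2$ is central in $\langle a,b\rangle$.

If $z$ is hyperbolic, then $\langle a,b\rangle$ acts by translations on its axis. The elements $a,b$ are conjugate in this subgroup, so they act on the axis by the same nonzero translation.

If $z$ is elliptic, then so are $x$ and $\Delta$. Their fixed sets are disjoint, since they generate the non-free group $\langle a,b\rangle$. In the subtree fixed by $z$, the elements $x$ and $x^k$ have the same fixed set. Hence $a=x^{-k}\Delta$ and $b=\Delta x^{-k}$ are hyperbolic, and their axes traverse the bridge between the two fixed sets in opposite directions.

Thus all generators are hyperbolic. Any two distinct oriented axes of generators share an edge, and they traverse their whole intersection in opposite directions. In particular, an edge lies on at most two distinct oriented axes.

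By Helly's property for trees, the axes have a common vertex. Each axis has two edges at that vertex, and shares at least one of them with every other axis. So there are at most three distinct oriented axes.

Since $|S|\ge7$, three generators have the same oriented axis and act on it by the same translation. They generate a triangle Artin group. The kernel of its map to $\mathbb Z$ sending each generator to $1$ fixes this axis pointwise, and is therefore free. But this kernel is never free for a triangle Artin group [WY, Proposition 7.4]. This contradiction proves the proposition. ∎
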